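# Nonuniqueness for uniformly elliptic Isaacs equations with Hölder coefficients, and stochastic differential games without a value

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uniformly elliptic Isaacs equations have unique viscosity solutions when their coefficients are Hölder continuous with exponent 1/2. We show that this exponent is optimal. For every $\theta<1/2$ we construct such an equation, with bounded $C^\theta$ coefficients, whose discounted, Cauchy and Dirichlet problems each have more than one solution. The associated nondegenerate game satisfies the Isaacs condition but has no value in feedback strategies. For pure-jump operators of order $\sigma\in(1,2)$, comparison fails for every $\theta<1-1/\sigma$. The construction also gives solutions of uniformly elliptic equations $F(D^2w)=0$ that are not in $W^{2,1}_{\rm loc}$.

## 1. Introduction

Since Fleming and Souganidis [FS], the standard route to the value of a zero-sum stochastic differential game has been the Isaacs condition together with uniqueness for the Isaacs equation. Luo, Wei and Wen [LWW] follow this route for infinite-horizon games with jumps. They remove dissipativity and monotonicity, but keep Lipschitz continuity in the state.

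A basic question is whether such regularity is needed when the noise is nondegenerate. For diffusions with one controller any Hölder exponent suffices, because solutions are classical [Sa1]. We show that this is false with two players.

### Setting

Fix $\sigma\in(1,2]$ and write $Tv(X,z)=v(X+z)-v(X)-Dv(X)\cdot z$.

- **Diffusions ($\sigma=2$).** Let $\mathcal E$ be the symmetric $d\times d$ matrices with the trace norm. Put $Jv(X)=D^2v(X)$ and $\langle\mathsf k,M\rangle=\operatorname{tr}(\mathsf kM)$.
- **Jumps ($\sigma<2$).** Let $\mathcal E=L^1(\mathbb R^d,|z|^{-d-\sigma}dz)$. Put $Jv(X)=Tv(X,\cdot)$ and $\langle \mathsf k,M\rangle=\int \mathsf k(z)M(z)|z|^{-d-\sigma}dz$.

In both cases $M^\pm$ are the positive and negative parts of $M\in\mathcal E$. We consider
$$F[v](X)=\sup_{a}\inf_{b}\big\{\langle \mathsf k^{ab}(X),Jv(X)\rangle+f^{ab}(X)\big\},\qquad \Lambda^{-1}\le \mathsf k^{ab}\le\Lambda,\quad |f^{ab}|\le\Lambda. \tag{1.1}$$
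The *Isaacs condition* says that sup and inf commute for every $X$ and every $M\in\mathcal E$ in place of $Jv(X)$.

### Previous results

For $\sigma=2$, Ishii and Lions [IL] proved uniqueness for $C^\theta$ coefficients with $\theta>1/2$. The best known result allows $\theta=\frac12-\varepsilon(d,\Lambda)$. It is due to Trudinger [Tr]; see also Jensen–Święch [JS], and Krylov [Kr], who surveys the problem. The counterexamples of Nadirashvili [Na] and Safonov [Sa2] require discontinuous coefficients.

For state-dependent jump kernels, comparison is known under additional regularity or structure conditions [MS, GMS, CLLT]. For Lipschitz diffusion games, existence of the value in feedback formulations is treated in [PZ, Si].

I know of no earlier counterexample to comparison for (1.1) with continuous coefficients, local or nonlocal.

(The preprint [Oh] asserts a comparison theorem with no continuity hypothesis, which would conflict with our results. Its stated conclusion is that a subsolution minus a supersolution attains its supremum on the boundary. This already fails for the equation $V=0$ in a ball, with subsolution $-|X|^2$ and supersolution $0$.)

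### New results

**Theorem 1.** *Let $1<\sigma\le2$ and $0<\theta<1-1/\sigma$. There are $d$ and $\Lambda$ such that, for every $\varepsilon>0$, there are an operator (1.1) on $\mathbb T^d$, with $a,b\in\mathbb N$, and functions $u,v\in C^1(\mathbb T^d)$ with the following properties.*

1. *Each coefficient is smooth in $X$, and the coefficients are bounded in $C^\theta$ uniformly in $a,b$ (and $z$).*
2. *The Isaacs condition holds.*
3. *$|u|,|v|\le\varepsilon$, and $F[u]\ge1$, $F[v]\le-1$ everywhere in the viscosity sense.*

Thus $u+1-\varepsilon$ is a subsolution of $V=F[V]$ and $v-1+\varepsilon$ is a supersolution. For $\varepsilon<1/2$ the subsolution is the larger at every point.

For $\sigma=2$, consider the game driven by a Brownian motion $\mathsf B$ with
$$dX_t=\sqrt{2\mathsf k^{a_tb_t}(X_t)}\,d\mathsf B_t,\qquad \text{payoff}\quad \mathbb E\int_0^1f^{a_tb_t}(X_t)\,dt .$$
A *feedback strategy* consists of a finite time grid, chosen by the player, and Borel rules that select an action at each grid time from the past of $X$. The action is held until the next grid time. Each pair of strategies determines a unique strong solution.

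**Theorem 2.** *Let $\sigma=2$ and $\theta<1/2$, and take $F$ from Theorem 1 with $\varepsilon<1/(4d\Lambda)$.*

*(a) Each of the following problems has at least two continuous viscosity solutions:*

- *$V=F[V]$ on $\mathbb T^d$;*
- *$\partial_tV=F[V]$ on $(0,1]\times\mathbb T^d$, with $V(0,\cdot)=0$;*
- *$F[V]=0$ in the unit ball, with $V=0$ on the boundary.*

*(b) From every initial point, the lower value of the game in feedback strategies is at most $-1+2\varepsilon$, and the upper value is at least $1-2\varepsilon$.*

So 1/2 is the smallest Hölder exponent that guarantees uniqueness for all uniformly elliptic Isaacs equations of second order. The substitution $V(e^{-t},X)$ turns the Cauchy problem into an infinite-horizon equation of the type studied in [LWW], with terminal value zero at infinity.

**Theorem 3.** *There is a dimension $d$ such that, for every $\epsilon>0$, some positively homogeneous, uniformly elliptic equation $F_0(D^2w)=0$ has a viscosity solution in a ball, smooth outside a closed null set, for which $|D^2w|^\epsilon$ is not locally integrable.*

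The singular solutions in [NTV] and [Ch] have integrable Hessians. Failure of $W^{2,1}$ regularity was recently shown for *linear* equations with measurable coefficients [UV].

**Scope.** The dimensions and ellipticity ratios are large. The jump kernels need not be symmetric, and I do not claim that $1-1/\sigma$ is optimal when $\sigma<2$. Theorem 2(a) also holds with compact action sets and jointly continuous coefficients (Remark 6.1). Theorem 2(b) is proved only for countable action sets.

### Method

We build a function $w$ that is singular on a Cantor-type set $\mathcal K$ and cannot be touched there by test functions. At each scale $w$ oscillates in most directions, while a few directions are *frozen*. The Hessian in the frozen directions is nearly traceless and determines the whole Hessian. This makes differences of Hessians indefinite.

We then construct a perturbation $\phi$ such that, for small $t$, every maximum of $\phi+tw$ lies in $\mathcal K$. Finally, we fit an operator to $w$ and to $w$ plus a small multiple of $\phi$.

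Recovering an operator from indefinite Hessian differences is an idea of Nadirashvili and Vlăduţ [NTV]. We use a McShane-type extension formula, as does [Ch]. The multiscale labels are inspired by Assouad's embedding [As] and Smale's solenoid. Holding one player's action fixed, as in Section 6, goes back to [Ni, FS].

## 2. The function $w$

### Parameters

Since $\theta/(1-\theta)<\sigma-1$, we can choose $\beta\in(0,\sigma-1)$ and an even integer $q\ge20$ with
$$\theta<(1-\theta)\Big(\beta-\frac3{q-3}\Big).$$
Put $B=3q+9$. Choose a multiple $p$ of $q$ such that $3p/q\ge B+1$ and $p(1-\beta)(1-3/q)\ge B+1$. Write $\operatorname{top}M$ for the largest eigenvalue of a symmetric matrix $M$.

**Lemma 2.1.** *There are $q_0$, $c_0>0$ and $\psi\in C^\infty(\mathbb T^{2q_0})$ such that, for either sign, wherever $\pm\psi\le c_0$ we have $\pm D^2\psi\ge c_0$ on a subspace of dimension $2p+1$.*

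*Proof.* Let $\psi_*(a,b)=\cos2\pi a+\cos2\pi b+\cos2\pi(a+b)$. Then
$$(\partial_a^2-\partial_a\partial_b+\partial_b^2)\psi_*=-4\pi^2\psi_*.$$
The three cosines never vanish together, so $D^2\psi_*\neq0$ everywhere. Hence $\pm\psi_*\le0$ implies $\operatorname{top}(\pm D^2\psi_*)>0$. By compactness, there is $c_0>0$ such that $\pm\psi_*\le c_0$ implies $\operatorname{top}(\pm D^2\psi_*)\ge c_0$.

Let $\psi$ be the sum of $q_0$ copies of $\psi_*$ in separate variables, where $(q_0-2p)c_0-6p>c_0$. If $\pm\psi\le c_0$, then at least $2p+1$ summands satisfy $\pm\psi_*\le c_0$. ∎

Our variables are $X=(x,y)\in\mathbb R^N\times\mathbb R^{N'}=\mathbb R^d$. Here $y=(y^{(i)})_{i\in\mathbb Z/2p}$ with $y^{(i)}\in\mathbb R^{2q_0}$. We split $\mathbb R^N=\bigoplus_IZ_I$ into coordinate blocks of dimension $3q_1$, indexed by the three-element subsets $I$ of $\mathbb Z/q$.

Put $S=3N+6N'+2p+1$. Since $S$ grows linearly in $q_1$, we can fix $q_1$ with $q_1(q_1-1)\ge S$. Identify the first $N$ coordinates of $\mathbb R^S$ with $\bigoplus_I Z_I$.

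**Lemma 2.2.** *There is a cubic form $P$ on $\mathbb R^S$, with square-free monomials, whose Hessian blocks $H_I(s)=D^2_{Z_I}P(s)$ satisfy*
$$\operatorname{top}(\pm H_I(s))\ge c|s|\qquad\text{for all } s \text{ and } I,$$
*for some $c>0$.*

*Proof.* The matrix $H_I(s)$ has zero diagonal and is linear in $s$. It therefore suffices to make every $H_I$ injective.

Fix $I$ and call its coordinates $a_i,b_i,c_i$, for $i\le q_1$. Assign to each remaining coordinate $z$ its own ordered pair $(i,i')$ with $i\ne i'$. For the cubic
$$\sum_ia_ib_ic_i+\sum_z z\,a_ib_{i'},$$
every coordinate of $s$ occurs as an entry of $H_I(s)$. So injectivity of each $H_I$ is a nonempty Zariski-open condition on $P$, and a generic $P$ satisfies all of these conditions. ∎

Two parameters remain. The number $\eta\in(0,\frac14]$ is fixed in Section 3. After that we take $n$ to be the $q$-th power of a sufficiently large integer. Define
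$$\lambda=2n^{1-3/q},\qquad h=\frac\eta n=\lambda^{-1-\alpha},\qquad \omega=h\lambda^2=\lambda^{1-\alpha},$$
$$g=\lambda^{1-\beta},\qquad A=(h\lambda)^{-p},\qquad\kappa=n^{-2/3}.$$
The second equation defines $\alpha$. Both $\lambda$ and $\sqrt n$ are integers.

As $n\to\infty$, we have $\alpha\to3/(q-3)$, while $g$, $\omega/g$, $\kappa\omega$ and $1/(h\lambda)$ tend to infinity. For large $n$,
$$\begin{gathered}\max(\omega,\sqrt n)\le\lambda\le n,\qquad \lambda/g\ge n^{3/q},\qquad g^p\ge n^{B+1},\\ n^{B+1}\le A\le\lambda^p,\qquad \theta<(1-\theta)(\beta-\alpha).\end{gathered}\tag{2.1}$$

**Constants.** The letters $C,c$ denote positive constants independent of $n$ and $\eta$. The symbol $o(1)$ refers to $n\to\infty$ with $\eta$ fixed. Constants written $C'$, or implied by $\lesssim$ and $\asymp$, may depend on $n$ and $\eta$. No constant depends on points, levels or the multipliers $t,t'$.

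### Boxes

The level-0 boxes are the integer translates of $Q=[-\frac12,\frac12]^N$. The *core* of a box is the concentric closed box of half the size.

To form the level-$(j+1)$ boxes, take each level-$j$ core and divide every side into $n$ equal parts, except the sides in those $Z_I$ with $j\in I\pmod q$. These blocks are *frozen at step $j$*.

Let $\ell_{j,I}$ be the side length in $Z_I$ at level $j$, and put $\omega_{j,I}=h^j\ell_{j,I}^{-2}$. Then
$$\ell_{j+q,I}=\lambda^{-q}\ell_{j,I},\qquad n^{-3}\le\lambda^j\ell_{j,I}\le n^3.$$
If $Z_I$ is frozen at exactly $k$ of the steps $j-i,\dots,j-1$, then $\omega_{j,I}/\omega_{j-i,I}=(4\eta)^in^{i-2k}$. We use two consequences.

If $I=\{j,j+1,j+2\}$, then $k\le3i/q$, so
$$\omega_{j-i,I}\le\omega^{-i}\omega_{j,I}.\qquad\text{In particular,}\quad \omega_{j,I}\ge\omega^j\ \text{ and }\ \ell_{j,I}\le\lambda^{-j}.\tag{2.2}$$
If $j\in I$ and the elements of $I$ have mutual cyclic distances at least 3, then $k\le i/3$, so
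$$\omega_{j-i,I}\le(4\eta n^{1/3})^{-i}\omega_{j,I}.\tag{2.3}$$

Let $\mathcal K$ be the set of $(x,y)$ such that $x$ lies in a core of every level. For $X\notin\mathcal K$, its *level* $l=l(X)$ is the first level at which $x$ is not in a core. Put $r(X)=\lambda^{-l(X)}$. Then
$$r(X)\asymp\operatorname{dist}(X,\mathcal K).$$
Indeed, $x$ lies in a level-$l$ box, and that box contains cores of all later levels. On the other hand, the level-$(l+1)$ cores are at distance $\gtrsim\lambda^{-l}$ from the complement of the level-$l$ cores.

### States

For $x$ in a level-$j$ box, let $\xi_j\in Q$ be its position after rescaling that box to $Q$. Put $\vartheta_j=\lambda^jy\in\mathbb T^{N'}$, and let $e(\vartheta)=(\cos2\pi\vartheta,\sin2\pi\vartheta)$, taken coordinatewise.

A box has at most $n^N$ children. Label them by $n^{-1/2}$-separated points of $[0,1]^{2N}$, using a rule that depends only on $j \bmod q$. Let $\nu_j$ be the label of the level-$(j+1)$ box containing $x$. Define
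$$\tau_0=0,\qquad\tau_{j+1}=\kappa\tau_j+\big(1,\nu_j,E(\vartheta_j)\big),\qquad E(\vartheta)=\big(e(\vartheta),e(\sqrt n\,\vartheta)\big).$$
The *state* at level $j$ is
$$s_j=\big(\xi_j,e(\vartheta_j),\tau_j,\mathbf e_j\big)\in\mathbb R^S,$$
where $\mathbf e_j$ is the basis vector of $\mathbb R^{2p}$ with index $j\bmod 2p$. Thus $1\le|s_j|\le C$. Inside a level-$j$ box, $\tau_j$ does not depend on $x$. Set $s_j=0$ for $j<0$.

Each state determines the earlier ones, in the following quantitative sense.

**Lemma 2.3.** *If $j\equiv j'\pmod{2p}$ and the states $s_j(X)$, $s_{j'}(Y)$ are defined, then for all $i\ge0$,*
$$|s_{j-i}(X)-s_{j'-i}(Y)|\le(C/\kappa)^i\,|s_j(X)-s_{j'}(Y)|.$$

*Proof.* It suffices to treat $i=1$. Let $\delta=|s_j(X)-s_{j'}(Y)|$. The claim is trivial if $j,j'\le0$ or if $\delta\ge\kappa$. If exactly one of $j,j'$ is positive, the first coordinate of $\tau$ gives $\delta\ge1$. So assume $j,j'\ge1$ and $\delta<\kappa$.

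The two last increments $(1,\nu,E)$ then differ by at most $C\kappa=o(n^{-1/2})$. Hence the labels agree, and the preceding $\xi$'s differ by at most $\delta$.

Let $z\in[-\frac12,\frac12]$ represent a coordinate of the difference of the preceding $\vartheta$'s. The first component of $E$ gives $|z|=o(n^{-1/2})$, and the second then gives $|z|=o(1/n)$. Thus $|\lambda z|<\frac12$, and the component $e(\vartheta_j)$ of the state gives $|\lambda z|\le C\delta$.

Since $\sqrt n\le\lambda$, the increments differ by at most $C\delta$. So the preceding $\tau$'s differ by at most $C\delta/\kappa$. ∎

### Definition and first properties

Fix a smooth $\chi$ with $0\le\chi\le1$, compactly supported in the interior of $Q$ and equal to 1 on $\frac34Q$. Let $\chi_j(x)=\chi(\xi_j)$ on the level-$j$ boxes and $\chi_j=0$ elsewhere. For $j<0$ put $\chi_j=1$. With $\psi_j(y)=\psi(\lambda^jy^{(j)})$, define
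$$v_j=h^j\big(\chi_jP(s_j)+A\chi_{j-p}\psi_j\big),\qquad w=\sum_{j\ge0}v_j.$$

These functions are periodic. For $1\le k\le3$,
$$\begin{gathered}|v_j|\le CAh^j,\qquad |D_y^kv_j|\le CAh^j\lambda^{kj},\qquad |D_y^kP(s_j)|\le C\lambda^{kj},\\ |D_x^kv_j|\le Ch^j(n^3\lambda^j)^k,\qquad |D^kv_j|\lesssim h^j\lambda^{kj}.\end{gathered}\tag{2.4}$$
The bound on $x$-derivatives uses $A\le\lambda^p$. In particular, $w\in C^{1,\alpha}$.

Near a point of level $l$ we have $\chi_j=1$ for $j<l$ and $\chi_j=0$ for $j>l$. Since $Ah^p=\lambda^{-p}$, the following hold near such a point:

- for $j<l$, the $Z_I$ block of $D^2v_j$ is $\omega_{j,I}H_I(s_j)$;
- for $l<j<l+p$, the function $v_j$ does not depend on $x$;
- $v_{l+p}=\lambda^{-p}h^l\chi_l\psi_{l+p}$, and all later $v_j$ vanish.

Suppose $l\ge1$, and take $j=l-1$ and $I=\{j,j+1,j+2\}$. By (2.2), the $Z_I$ block of $D^2w$ is $\omega_{j,I}(H_I(s_j)+o(1))$. Therefore $w$ is smooth off $\mathcal K$, and
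$$1+|D^2w|\asymp r^{\alpha-1},\qquad|D^3w|\lesssim r^{\alpha-2}.\tag{2.5}$$

**Lemma 2.4.** *For $X\in\mathcal K$ and either sign, there are arbitrarily small $z\neq0$ with*
$$\pm\big(w(X+z)+w(X-z)-2w(X)\big)\ge c|z|^{1+\alpha}.$$
*In particular, no $C^2$ function touches $w$ from above or below at $X$.*

*Proof.* Fix $j$ and let $I=\{j,j+1,j+2\}$. By Lemma 2.2, choose $z\in Z_I$ with $|z|=\ell_{j,I}/8$ and $\pm H_I(s_j)[z,z]\ge c|z|^2$. Every $\chi_i$ with $i\le j$ equals 1 at the three points. So the second difference equals
$$\sum_{i\le j}\omega_{i,I}H_I(s_i)[z,z]+O(h^{j+1}).$$
By (2.2) the term $i=j$ dominates. It has the required sign, and its size is at least $ch^j\ge c|z|^{1+\alpha}$. ∎

## 3. Differences of Hessians are indefinite

Remove a smooth function from $w$ and regroup:
$$w^\circ=w-A\sum_{j<p}h^j\psi_j=\sum_{j\ge0}h^jG_j,\qquad G_j=\chi_j\big(P(s_j)+\lambda^{-p}\psi_{j+p}\big).$$
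On each box, $G_j$ is a smooth function of $(\xi_j,\vartheta_j,\tau_j)$ that depends only on $j\bmod2p$. In these variables, its Hessian in $\xi_j$ has $C^1$ norm at most $C$.

**Proposition 3.1.** *For small $\eta$ and large $n$, the following holds. If $X,Y\notin\mathcal K$ have levels at least 3 and $t,t'\ge0$, then $\Delta=tD^2w^\circ(X)-t'D^2w^\circ(Y)$ satisfies*
$$|\Delta|\lesssim\operatorname{top}(\pm\Delta).$$

*Proof.* Let $l,l'$ be the two levels. After possibly exchanging $X$ and $Y$, one of two cases occurs.

- **(i)** $l-l'\equiv i_0\pmod q$ with $i_0\in\{0,1,2\}$. Put $j=l-1-i_0$, $j'=l'-1$ and $I=\{j,j+1,j+2\}$.
- **(ii)** The cyclic distance between $l$ and $l'$ is at least 3. Put $j=l-1$ and $j'=l'-1$. Choose $I$ containing $j$ and $j'$, with mutual cyclic distances at least 3.

Put $s=s_j(X)$, $s'=s_{j'}(Y)$ and $\delta=|s-s'|$. Let $M_X=\omega_{j,I}^{-1}D^2w^\circ(X)$. The block $Z_I$ is frozen at steps $j,\dots,l-1$. Hence the $Z_I$ block of $M_X$ is $H_I(s)+R_X$, where
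$$R_X=\sum_{i=1}^j\frac{\omega_{j-i,I}}{\omega_{j,I}}H_I(s_{j-i})+\sum_{i=1}^3(4h)^iD^2_{Z_I}G_{j+i}.\tag{3.1}$$
Here $G_{j+i}$ is differentiated in its own variable $\xi_{j+i}$, and the terms with $j+i>l$ vanish. Define $M_Y$ and $R_Y$ in the same way, using $j'$.

We claim that, with $\varrho=C\eta+o(1)$,
$$|R_X|,|R_Y|\le\varrho,\qquad |M_X|,|M_Y|\lesssim1,\qquad|R_X-R_Y|\le\varrho\delta,\qquad|M_X-M_Y|\lesssim\delta.\tag{3.2}$$
The first two bounds follow from (2.2), (2.3) and (2.5). If $j\not\equiv j'\pmod{2p}$, then $\delta\ge1$ and the last two follow as well. So assume $j\equiv j'\pmod {2p}$, which puts us in case (i).

*Earlier levels.* The weights in the first sum of (3.1) are the same for $X$ and $Y$. By (2.2) and Lemma 2.3, these sums differ by at most
$$C\sum_{i\ge1}\Big(\frac{C}{\kappa\omega}\Big)^i\delta=o(1)\,\delta.$$
The convention $s_i=0$ for $i<0$ covers the case $j\neq j'$.

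*Later levels.* For $X$ and $Y$, the second sum in (3.1) is one and the same function of $(\xi,\vartheta,\tau)$, evaluated at levels $j$ and $j'$ respectively. It is defined on the product of $Q$, a torus and a cube. It is smooth because $\chi$ vanishes near $\partial Q$. The passage from one level to the next has derivative at most $Cn$. So this function has Lipschitz constant at most $C\sum_{i=1}^3(Chn)^i\le C\eta$. This proves the third bound.

*The full Hessian.* In the coordinates $(\xi_j,\vartheta_j)$, the Hessians of $G_j,\dots,G_{j+3}$ are smooth functions of $(\xi_j,\vartheta_j,\tau_j)$ and of
$$D^k_{\vartheta_j}\tau_j=\sum_{i=1}^j\kappa^{i-1}\lambda^{-ki}\big(0,0,D^kE(\vartheta_{j-i})\big),\qquad k=1,2.$$
By Lemma 2.3, these quantities differ at the two points by $\lesssim\delta$.

The same argument at level $j-i$ bounds the difference of the normalized Hessians of $G_{j-i}$ and $G_{j'-i}$ by $C'(C/\kappa)^i\delta$. Returning to the original coordinates and dividing by $\omega_{j,I}$, respectively $\omega_{j',I}$, multiplies their entries by factors that agree for the two points and are $\lesssim\omega^{-i}$. Summing over $i$ completes the proof of (3.2).

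Now put $\mu=t\omega_{j,I}$, $\mu'=t'\omega_{j',I}$ and $\Theta=|\mu-\mu'|+\min(\mu,\mu')\delta$. The last $2p$ coordinates of $\mu s-\mu's'$ add up to $\mu-\mu'$. It follows that $\Theta\le C|\mu s-\mu's'|$.

By (3.2), $|\Delta|\lesssim\Theta$, and the $Z_I$ block of $\Delta$ is within $\varrho\Theta$ of $H_I(\mu s-\mu's')$. Lemma 2.2 gives $\operatorname{top}(\pm\Delta)\ge(c-\varrho)\Theta$. We fix $\eta$ so that $\varrho\le c/2$ for all large $n$. ∎

**Proof of Theorem 3.** Fix any admissible $\sigma$ and $\theta$. Let $\mathcal M^+(M)=\Lambda_0\operatorname{tr}M^+-\operatorname{tr}M^-$. For large $\Lambda_0$, Proposition 3.1 gives $\mathcal M^+(\Delta)\ge0$. Hence
$$F_0(M)=\inf\big\{\mathcal M^+(M-tD^2w^\circ(Y)):\ t\ge0,\ Y\notin\mathcal K,\ l(Y)\ge3\big\}$$
vanishes at $0$ and at every $D^2w^\circ(X)$ with $l(X)\ge3$. It is finite, positively homogeneous and uniformly elliptic. By Lemma 2.4, $w^\circ$ is a viscosity solution in a small ball centered at a point of $\mathcal K$.

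In any fixed level-$j$ box, the points of level $l\ge j$ occupy the fraction $(1-2^{-N})2^{-N(l-j)}$. At these points $|D^2w^\circ|\gtrsim\omega^l$ for large $l$. The dimension does not depend on $n$, so we may take $n$ with $\omega^\epsilon\ge2^N$. The integral of $|D^2w^\circ|^\epsilon$ then diverges near every point of $\mathcal K$. ∎

## 4. A perturbation whose maxima lie in $\mathcal K$

Choose $\varphi\in C_c^\infty(-\frac34,\frac34)$ with $\varphi''(s)\ge0$ for $|s|\ge\frac14$ and $\varphi''(s)\ge1$ for $\frac14\le|s|\le\frac12$.

The level-$j$ boxes are all the products of certain intervals, one for each coordinate. For the coordinate $x_i$, let these intervals have length $\ell$ and centers $\bar x$. Define
$$\varphi_{j,i}(x_i)=g^j\ell^2\sum_{\bar x}\varphi\Big(\frac{x_i-\bar x}{\ell}\Big),\qquad\Phi(x)=n^{7-B}\sum_{j\ge0}\chi_{j-3q}(x)\sum_{i=1}^N\varphi_{j,i}(x_i).$$
The $k$-th derivatives of the $j$-th term of $\Phi$ are $\lesssim\lambda^{j(k-1-\beta)}$.

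**Lemma 4.1.** *At a point of level $l$ we have $|D^2\Phi|\le Cn^{-2}g^l$. Moreover, $\partial_{x_i}^2\Phi\ge\frac12n^{7-B}g^l$ for some $i$.*

*Proof.* Only the terms $j\le l+3q$ occur, and only the last has a nonconstant cutoff. Omit the factor $n^{7-B}=n^{-3q-2}$ for the moment. By (2.1), the terms in which that cutoff is differentiated are at most
$$Cg^l(g/\lambda)^{3q}\big(n^6+n^{12}\lambda^{-3q}\big)\le Cn^{-3}g^l.$$
The other terms are at most $Cg^{l+3q}\le Cn^{3q}g^l$. This gives the upper bound.

Some coordinate $x_i$ lies in a level-$l$ interval but outside its middle half. For this $i$ we have $\varphi_{l,i}''\ge g^l$, and $\varphi_{j,i}''\ge0$ for all $j>l$. The terms $j<l$ contribute at least $-Cg^{l-1}$. This gives the lower bound. ∎

Define
$$\epsilon_i=(g/\omega)^i,\qquad\gamma_i=\frac{\epsilon_i}{Ah^i},\qquad W_i=\sum_{j\ge i}v_j,\qquad \phi=\Phi-\frac12\sum_{i\ge0}\gamma_iW_i^2.$$
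By (2.4), $|\gamma_iW_i|\le C\epsilon_i$ and the series for $\phi$ converges in $C^1$. The function $\rho=\sum_i\gamma_iW_i$ is bounded.

For $t\in\mathbb R$ put $t_j=t-\sum_{i\le j}\gamma_iW_i$, so that $t_{-1}=t$. Off $\mathcal K$,
$$D^2(\phi+tw)=D^2\Phi+\sum_jt_jD^2v_j-\sum_i\gamma_i\,DW_i\otimes DW_i.\tag{4.1}$$

The next lemma says that, near each point, $\phi$ is a multiple of $w$ plus a smoother remainder.

**Lemma 4.2.** *Fix $X$ and let $\phi_X=\phi+\rho(X)w$. Then $|T\phi_X(X,z)|\lesssim|z|^{1+\beta}$. If $X\notin\mathcal K$, then also*
$$|D^k\phi_X|\lesssim r(X)^{1+\beta-k}\qquad(k=2,3)$$
*on the ball about $X$ of radius $\frac12\operatorname{dist}(X,\mathcal K)$.*

*Proof.* Take $t=\rho(X)$, so that $|t_j(X)|\lesssim\epsilon_j$. We have
$$T\phi_X(X,z)=T\Phi(X,z)+\sum_jt_j(X)\,Tv_j(X,z)-\frac12\sum_j\gamma_j\big(W_j(X+z)-W_j(X)\big)^2.$$
Since $\epsilon_jh^j=\lambda^{-j(1+\beta)}$, the $j$-th term of each of the three series is
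$$\lesssim\lambda^{-j(1+\beta)}\min\big(\lambda^{2j}|z|^2,\lambda^j|z|\big).$$
Summing over $j$ gives the first assertion.

On the stated ball, only indices $j\le l(X)+C'$ occur. Also $|Dt_j|\lesssim\epsilon_j\lambda^j$, so $|t_j|\lesssim\epsilon_j$ throughout the ball. Moreover, on the ball,
$$\gamma_j|DW_j|\lesssim\epsilon_j\lambda^j,\qquad |DW_j|\lesssim(h\lambda)^j,\qquad|D^2W_j|\lesssim\omega^{l(X)}.$$
Inserting these bounds in (4.1) and in its derivative gives $|D^2\phi_X|\lesssim g^{l(X)}$ and $|D^3\phi_X|\lesssim(g\lambda)^{l(X)}$. ∎

**Proposition 4.3.** *Let $X$ have level $l$ and let $t\in\mathbb R$. If $l=0$, assume $|t|<c_0/2$. Then*
$$\operatorname{top}D^2(\phi+tw)(X)\gtrsim\Gamma,\qquad\text{where }\ \Gamma=g^l+|t-\rho(X)|\,\omega^l.$$

*Proof.* We repeatedly use
$$\epsilon_i\omega^i=g^i,\qquad\gamma_i(h\lambda)^{2i}=g^i/A,\qquad |t_i-t_{i'}|\le C\epsilon_{i+1}\quad(i\le i').$$

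First, the rank-one terms in (4.1) are small in the $x$-directions:
$$\sum_i\gamma_i|D_xW_i|^2\le Cn^6g^l/A\le Cn^{5-B}g^l.\tag{4.2}$$
For $i\le l$, this uses $|D_xW_i|\le Cn^3(h\lambda)^i$. For $l<i\le l+p$, it uses
$$|D_xW_i|=|D_xv_{l+p}|\le Cn^3\lambda^{-p}(h\lambda)^l,\qquad\gamma_i\lambda^{-2p}\le\gamma_l(g/\omega^2)^p\le\gamma_l.$$

**Case 1: $|t_{l-1}|\ge c_0\epsilon_l/2$.** By hypothesis, $l\ge1$ in this case. Put $j=l-1$ and $I=\{j,j+1,j+2\}$, and consider the $Z_I$ block of (4.1). Its main term is $t_j\omega_{j,I}H_I(s_j)$. We compare the other terms with $|t_j|\omega_{j,I}$.

- Since $|t_{j-i}|\le C|t_j|(\omega/g)^i$, the earlier levels contribute at most $Cg^{-1}|t_j|\omega_{j,I}$, by (2.2).
- The levels $l$ and $l+p$ contribute at most $Ch|t_j|\omega_{j,I}$.
- $\Phi$ and the rank-one terms contribute at most $Cn^{-2}g^l$, whereas $|t_j|\omega_{j,I}\ge cg^l/\omega\ge cg^l/n$.

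By Lemma 2.2, the largest eigenvalue is at least $c|t_j|\omega^j\gtrsim\Gamma$.

In the remaining cases $|t_{l-1}|<c_0\epsilon_l/2$. Then $\Gamma\le Cg^l$, $|t_{l+p}|\le C\epsilon_l$, and $|t_j|\le C\epsilon_j$ for $j\le l$.

**Case 2: $|t_l|\ge n^{-B}\epsilon_l$.** We have
$$t_l=t_{l-1}-\epsilon_l\big(\psi_l+O(h+1/A)\big).$$
So $\psi_l>c_0$ forces $t_l<0$, and $\psi_l<-c_0$ forces $t_l>0$. Hence $\operatorname{sgn}(t_l)\,\psi_l\le c_0$.

Lemma 2.1 gives a $(2p+1)$-dimensional space of $y^{(l)}$-directions on which $t_lD^2\psi_l\ge c_0|t_l|\lambda^{2l}$. Choose a unit vector in this space orthogonal to the at most $2p$ vectors $DW_i$ with $l-p<i\le l+p$. In this direction, the term $t_lAh^lD^2\psi_l$ of (4.1) is at least $c_0n^{-B}Ag^l$.

The other nonzero terms are:

- those containing $P(s_j)$, with $j\le l$, which total at most $Cg^l$;
- those containing $\psi_j$, with $j\equiv l\pmod{2p}$ and $j\le l-2p$, which total at most $CAg^{l-2p}$;
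- the rank-one terms with $i\le l-p$, which total at most $CAg^{l-p}$.

By (2.1) their sum is at most $Cn^{-B-1}Ag^l$. So the largest eigenvalue is $\gtrsim g^l$.

**Case 3: $|t_l|<n^{-B}\epsilon_l$.** Use the coordinate direction given by Lemma 4.1, in which $\Phi$ contributes at least $\frac12n^{7-B}g^l$. The levels $j<l$ contribute nothing, because each $H_I$ has zero diagonal. The levels $l$ and $l+p$ contribute at most
$$C(n^{-B}+\lambda^{-p})\,\epsilon_l\,n^6\omega^l\le Cn^{6-B}g^l.$$
Together with (4.2), this shows that the largest eigenvalue is $\gtrsim g^l$. ∎

## 5. Proof of Theorem 1

From now on $n$ is fixed. Put $m=r^{1+\alpha-\sigma}$ and $m_*=r^{1+\beta-\sigma}$, so that $1\le m_*\le m$. The norm $\|\cdot\|$ is that of $\mathcal E$, and distances are taken on the torus.

**Lemma 5.1.** *For $X,Y\notin\mathcal K$:*

**(H1)** *$1+\|Jw(X)\|\asymp m(X)$. If $|X-Y|\le\frac14\operatorname{dist}(X,\mathcal K)$, then $\|Jw(X)-Jw(Y)\|\lesssim m(X)|X-Y|/r(X)$.*

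**(H2)** *For $t,t'\ge0$, the element $M=tJw(X)-t'Jw(Y)$ satisfies $\|M\|\lesssim\|M^+\|+t+t'$.*

**(H3)** *$\|J\phi_X(X)\|\lesssim m_*(X)$.*

**(H4)** *For $t\in\mathbb R$, the element $M=J(\phi+tw)(X)$ satisfies $1+\|M\|\lesssim\|M^+\|+|t|$.*

*Proof.* In (H4), the case $l(X)=0$ and $|t|\ge c_0/2$ follows from (H1) and (H3), since the left side is then $\lesssim|t|$. We exclude this case below.

For $\sigma=2$, the four statements follow from (2.5), Proposition 3.1, Lemma 4.2 and Proposition 4.3. In (H2), the term $t+t'$ absorbs the smooth difference $w-w^\circ$ and the bounded Hessians at levels below 3.

Now let $\sigma<2$.

*(H1) and (H3).* We have
$$|Tw|\lesssim\min\big(r^{\alpha-1}|z|^2,|z|^{1+\alpha}\big),\qquad|D_XTw|\lesssim\min\big(r^{\alpha-2}|z|^2,r^{\alpha-1}|z|\big),$$
and $|T\phi_X(X,z)|\lesssim\min(r^{\beta-1}|z|^2,|z|^{1+\beta})$. Since $1+\alpha<1+\beta<\sigma$, integration gives (H3) and the upper bounds in (H1). The lower bound in (H1) follows from (2.5) and Taylor's formula on $|z|\le r/C'$.

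*(H4).* Write $\phi+tw=\phi_X+(t-\rho(X))w$. On the ball of Lemma 4.2, its second and third derivatives are $\lesssim\Gamma$ and $\lesssim\Gamma/r$. By Proposition 4.3, $M(z)\gtrsim\Gamma|z|^2$ on the part $|z|\le r/C'$ of a cone of fixed aperture. Hence $\|M^+\|\gtrsim\Gamma r^{2-\sigma}$. On the other hand, (H1) and (H3) give $1+\|M\|\lesssim\Gamma r^{2-\sigma}$.

*(H2).* We deduce this from its Hessian version, which holds for the present $w$ by Proposition 3.1. Define
$$F_1(M')=\inf_{Y'\notin\mathcal K}\mathcal M^+\big(M'-t'D^2w(Y')\big).$$
For large $\Lambda_0$, this is a finite, uniformly elliptic operator with constant coefficients. Using Lemma 2.4 on $\mathcal K$, we have in the viscosity sense
$$F_1(D^2(tw))\ge-C'(t+t'),\qquad F_1(D^2(t'w))\le0.$$
The function $M(z)$ equals $tw(X+z)-t'w(Y+z)$ up to an affine function. By [CC, Theorem 5.3], it is a subsolution of a Pucci inequality with right side $-C'(t+t')$. Exchanging the roles of the two terms shows the same for $-M$. Also $M(0)=0$.

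Apply the Harnack inequality to $\sup_{B_{2R}}M-M$, and then the local maximum principle to $M$ [CC, Theorems 4.3 and 4.8]. This yields
$$\sup_{B_R}|M|\lesssim\sup_{B_{2R}}M+(t+t')R^2\lesssim R^{-d}\int_{B_{4R}}M^+\,dz+(t+t')R^2.$$
Multiply by $R^{-\sigma}$ and sum over dyadic $R\le1$. This bounds the part of $\|M\|$ coming from $|z|\le1$ as required. The part coming from $|z|>1$ is $\lesssim t+t'$. ∎

### A compatibility inequality

Fix $\varsigma>0$ with $\varsigma|\rho|\le\frac12$, and put $u=w+\varsigma\phi$. For each $X$,
$$u=(1-\varsigma\rho(X))\,w+\varsigma\phi_X.$$
By Lemmas 2.4 and 4.2, no $C^2$ function touches $u$ or $w$ at a point of $\mathcal K$. So viscosity inequalities need only be checked off $\mathcal K$, where both functions are smooth.

On $\mathcal E\times\mathbb R$, with norm $\|M\|+|\mu|$, define
$$\mathcal P(M,\mu)=\Lambda_1\|M^+\|-\|M^-\|+\Lambda_1|\mu|.$$
This is the support function of the convex, weak-* compact set
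$$\mathcal C=\{(\mathsf k,f):1\le\mathsf k\le\Lambda_1,\ |f|\le\Lambda_1\}.$$
Note that $\mathcal P(M,\mu)=(\Lambda_1+1)\|M^+\|+\Lambda_1|\mu|-\|M\|$.

Write $\hat w(Y)=(Jw(Y),1)$ and $\hat u(X)=(Ju(X),1)$. For large $\Lambda_1$ and all $t\ge0$,
$$\mathcal P(-\hat w(Y))\gtrsim m(Y),\tag{5.1}$$
$$\mathcal P(\hat u(X)-t\hat w(X))\ge1,\tag{5.2}$$
$$\mathcal P(\hat u(X)-t\hat w(Y))\ge\|Ju(X)-tJw(Y)\|-C'm_*(X).\tag{5.3}$$
Inequality (5.1) follows from (H1) and (H2). Inequality (5.2) follows from (H4) with multiplier $(1-t)/\varsigma$. Inequality (5.3) follows from (H2), (H3) and $t\le1+|1-t|$.

**Lemma 5.2.** *For some $L$, all $X,Y\notin\mathcal K$ and all $t\ge0$,*
$$\mathcal P(\hat u(X)-t\hat w(Y))+L\,t\,m(Y)|X-Y|^\theta\ge1.$$

*Proof.* Suppose $\mathcal D=1-\mathcal P(\hat u(X)-t\hat w(Y))$ is positive, and write $r=r(X)$. By (5.2) and (5.3),
$$\mathcal D\lesssim t\|Jw(X)-Jw(Y)\|,\qquad\mathcal D+\|Ju(X)-tJw(Y)\|\lesssim m_*(X)=r^{\beta-\alpha}m(X).$$

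If $r$ is below a fixed small constant, the second bound together with (H1) and (H3) gives $t\,m(Y)\gtrsim m(X)$. Hence
$$\mathcal D\lesssim t\,m(Y)\,r^{\beta-\alpha}.\tag{5.4}$$
If $r$ is above that constant, then $m(X)\lesssim1\le m(Y)$, and (5.4) follows from the first bound.

We also have
$$\mathcal D\lesssim t\,m(Y)\,|X-Y|/r.\tag{5.5}$$
When $|X-Y|\le\frac14\operatorname{dist}(X,\mathcal K)$, this follows from the first bound and (H1), since $m(X)\asymp m(Y)$. Otherwise it follows from (5.4).

Interpolating between (5.4) and (5.5) gives
$$\mathcal D\lesssim t\,m(Y)\,|X-Y|^\theta\, r^{(1-\theta)(\beta-\alpha)-\theta}.$$
The last exponent is positive by (2.1), and $r\le1$. ∎

### The operator

For $\zeta\in\mathcal E\times\mathbb R$ and $X\in\mathbb T^d$, define
$$\hat F(\zeta,X)=\inf_{Y\notin\mathcal K,\ t\ge0}\Big\{\mathcal P(\zeta-t\hat w(Y))+L\,t\,m(Y)|X-Y|^\theta\Big\}.$$
Taking $t=0$ gives $\hat F\le\mathcal P$. By subadditivity,
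$$\mathcal P(\zeta-t\hat w(Y))\ge t\,\mathcal P(-\hat w(Y))-\mathcal P(-\zeta).$$
So by (5.1), the infimum is finite and may be restricted to $t\,m(Y)\le C'\|\zeta\|$. It follows that $\hat F$ is positively homogeneous in $\zeta$ and that, for some $L_1$,
$$\hat F(\zeta,X)-\hat F(\zeta',X)\le\mathcal P(\zeta-\zeta'),\qquad|\hat F(\zeta,X)-\hat F(\zeta,X')|\le L_1\|\zeta\|\,|X-X'|^\theta.\tag{5.6}$$
Lemma 5.2, and the choice $Y=X$, $t=1$, give
$$\hat F(\hat u(X),X)\ge1,\qquad\hat F(\hat w(X),X)\le0\qquad(X\notin\mathcal K).\tag{5.7}$$

### A representation satisfying the Isaacs condition

Let $(\zeta_a,X_a)_{a\in\mathbb N}$ be dense in $\{\|\zeta\|=1\}\times\mathbb T^d$. Fix $a$ and $b$. There is $\mathbf c_2\in\mathcal C$ with
$$\langle\mathbf c_2,\zeta_a\rangle\ge\hat F(\zeta_a,X_b),\qquad\langle\mathbf c_2,\zeta_b\rangle\le\hat F(\zeta_b,X_b).$$
Otherwise, separating the compact convex image of $\mathcal C$ in $\mathbb R^2$ from a closed quadrant would give $t,t'\ge0$ with
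$$\mathcal P(t\zeta_a-t'\zeta_b)<\hat F(t\zeta_a,X_b)-\hat F(t'\zeta_b,X_b),$$
contrary to (5.6).

Let $\delta=L_1|X_a-X_b|^\theta$, and define $\mathbf c_1$ as follows.

- If $\delta\le\frac12$, put $\mathbf c_1=\mathbf c_2+\delta\mathbf n$, where $\mathbf n$ is a functional of norm 1 with $\langle\mathbf n,\zeta_a\rangle=1$.
- If $\delta>\frac12$, choose $\mathbf c_1\in\mathcal C$ with $\langle\mathbf c_1,\zeta_a\rangle=\mathcal P(\zeta_a)$.

In both cases $\langle\mathbf c_1,\zeta_a\rangle\ge\hat F(\zeta_a,X_a)$ and $\|\mathbf c_1-\mathbf c_2\|\lesssim|X_a-X_b|^\theta$.

If $X_a=X_b$, let $\mathbf c^{ab}\equiv\mathbf c_2$. Otherwise take a smooth $\pi:\mathbb T^d\to[0,1]$ with $\pi(X_a)=1$, $\pi(X_b)=0$ and $|D\pi|\le C/|X_a-X_b|$, and let
$$\mathbf c^{ab}=\mathbf c_2+\pi\,(\mathbf c_1-\mathbf c_2).$$
Write $\mathbf c^{ab}=(\mathsf k^{ab},f^{ab})$. These fields are smooth and uniformly bounded in $C^\theta$, and $\frac12\le\mathsf k^{ab}\le\Lambda_1+\frac12$. For all $a,b$,
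$$\langle\mathbf c^{ab}(X_a),\zeta_a\rangle\ge\hat F(\zeta_a,X_a),\qquad\langle\mathbf c^{ab}(X_b),\zeta_b\rangle\le\hat F(\zeta_b,X_b).$$
By density, equicontinuity and homogeneity,
$$\sup_a\inf_b\langle\mathbf c^{ab}(X),\zeta\rangle\ \ge\ \hat F(\zeta,X)\ \ge\ \inf_b\sup_a\langle\mathbf c^{ab}(X),\zeta\rangle.$$
Since $\sup\inf\le\inf\sup$ always holds, all three quantities are equal. This is the Isaacs condition. By (5.7), $F[u]\ge1$ and $F[w]\le0$ in the viscosity sense.

Replace $u$ by $2u$ and $f^{ab}$ by $2f^{ab}-1$, and put $v=2w$. Then $F[u]\ge1$ and $F[v]\le-1$.

Finally, for a large integer $R$, replace $u,v$ by $R^{-\sigma}u(R\,\cdot)$ and $R^{-\sigma}v(R\,\cdot)$, and evaluate the coefficients at $RX$ (and $Rz$). This gives $|u|,|v|\le\varepsilon$ without changing $d$, $\Lambda$ or the two inequalities. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Here $\sigma=2$, and we write $F[V]=F(D^2V,X)$.

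**(a)** Let $F_\delta$ be obtained by mollifying the coefficients at scale $\delta$. For a suitable $C'$, the operators
$$F_\delta^\pm(M,X)=F_\delta(M,X)\pm C'\delta^\theta(1+\|M\|)$$
satisfy $F_\delta^-\le F\le F_\delta^+$ and converge locally uniformly to $F$.

For small $\delta$ they are Isaacs operators with Lipschitz coefficients and common ellipticity constants. For each of the three problems they therefore satisfy comparison and have solutions $V_\delta^\pm$ [IL, CIL]. By the Krylov–Safonov estimates up to the boundary, subsequences converge uniformly to solutions $V^\pm$ of the problem for $F$.

The functions
$$u+1-\varepsilon,\qquad u+t-\varepsilon,\qquad u+\frac{1-|X|^2}{2d\Lambda}-\varepsilon$$
are subsolutions of the respective problems for $F$, hence for $F_\delta^+$. So they lie below $V^+$. Likewise
$$v-1+\varepsilon,\qquad v-t+\varepsilon,\qquad v-\frac{1-|X|^2}{2d\Lambda}+\varepsilon$$
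lie above $V^-$. Hence $V^+>0>V^-$ at $X=0$, with $t=1$ in the Cauchy problem.

**(b)** For a fixed action $a$, let
$$F^a(M,X)=\inf_b\{\operatorname{tr}(\mathsf k^{ab}(X)M)+f^{ab}(X)\}.$$
This operator is concave and $F^a\le F$. By the Evans–Krylov–Safonov theory ([Sa1]; see also [CC, Chapter 8]), the equation
$$v^a-\delta F^a(D^2v^a,X)=v$$
has a solution in $C^{2,\theta'}(\mathbb T^d)$ for some $\theta'\in(0,\theta]$. For fixed $\delta>0$, its norm is bounded uniformly in $a$.

At a maximum of $v^a-v$, the function $v^a$ minus a constant touches $v$ from below. So $F^a(D^2v^a,X)\le-1$ there, and the maximum is at most $-\delta$. The equation then gives
$$F^a(D^2v^a,X)=(v^a-v)/\delta\le-1\quad\text{everywhere}.$$
For smooth $\tilde v$, evaluating the equation at a minimum of $v^a-\tilde v$ gives $v^a\ge\tilde v-\|v-\tilde v\|_\infty-C_{\tilde v}\delta$. Thus $v^a\to v$ as $\delta\to0$, uniformly in $X$ and $a$.

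Fix any strategy of the maximizer, and let $K$ be the number of its grid intervals. The minimizer refines this grid to mesh $\delta'$. At each of his grid times, the maximizer's current action $a$ is a known function of the past of $X$. He plays the least $b$ such that, at the current state,
$$\operatorname{tr}(\mathsf k^{ab}D^2v^a)+f^{ab}\le-1+\delta'.$$
The left side is Hölder continuous in $X$, uniformly in $a$ and $b$.

Apply Itô's formula to $v^a$ on each of the $K$ intervals and add the results. This gives
$$\mathbb E\int_0^1f^{a_tb_t}(X_t)\,dt\le-1+2\varepsilon+2K\sup_a\|v^a-v\|_\infty+\delta'+C_\delta(\delta')^{\theta'/2}.$$
Let $\delta'\to0$ and then $\delta\to0$. The maximizer's strategy was arbitrary, so the lower value is at most $-1+2\varepsilon$.

By the Isaacs condition, $F\le\sup_a\{\operatorname{tr}(\mathsf k^{ab}M)+f^{ab}\}$ for every fixed $b$. The same argument, with $u$ in place of $v$ and the players exchanged, shows that the upper value is at least $1-2\varepsilon$. ∎

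**Remark 6.1 (compact action sets).** Let $\mathcal V$ be the set of all coefficient fields $(\mathsf k,f)$ obeying our ellipticity, size and $C^\theta$ bounds. It is convex and compact, and its uniform and $L^2$ topologies coincide. Let $\mathcal U$ be the closure, in the Hausdorff metric, of the family of sets $\overline{\operatorname{conv}}\{(\mathsf k^{ab},f^{ab}):b\in\mathbb N\}$, $a\in\mathbb N$. This family is also compact.

Assign to $(U,\mathbf c)\in\mathcal U\times\mathcal V$ the $L^2$ projection of $\mathbf c$ onto $U$. This map is continuous, and its sup-inf operator is again $F$. Every compact metric space is a continuous image of the Cantor set. So Theorem 2(a) also holds with compact action sets in $\mathbb R$ and jointly continuous coefficients, as assumed in [LWW]. This representation need not satisfy the Isaacs condition.
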